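# Identity testing is a null cone problem: universality of 3-tensor invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the invariants of $\mathrm{SL}_N^3$ on $\mathbb C^N\otimes\mathbb C^N\otimes\mathbb C^N$ simulate arbitrary arithmetic circuits. A circuit for a polynomial $f$ yields a tensor $T(x)$ of polynomial size, with constants and variables as entries, on which every homogeneous invariant is a scalar multiple of a power of $f(x)$. The tensor lies in the null cone exactly when $f(x)=0$. Consequently, polynomial identity testing for general circuits reduces to null cone membership for 3-tensors, and computing the capacity of a 3-tensor to high precision is PosSLP-hard. We also show that the 3-tensor null cone problem is complete for a large class of null cone problems, and prove unconditionally that Noether normalization of its invariant ring needs circuits of size $2^{N^{\Omega(1)}}$.

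## 1. Introduction

Let $\Gamma_N=\mathrm{SL}_N(\mathbb C)^3$ act on $\mathcal T_N=(\mathbb C^N)^{\otimes3}$. The *capacity* of a tensor is
$$\operatorname{cap}(T)=\inf_{g\in\Gamma_N}\|gT\|.$$
The tensor is *null*, or lies in the *null cone*, if $\operatorname{cap}(T)=0$. Computing the capacity is a geodesically convex optimization problem. The same definitions apply to other reductive group actions. One example is the diagonal action of $\mathrm{SL}_N$ on symmetric tensors, that is, on cubic forms.

Mulmuley [Mul] conjectured that invariant rings have succinctly encoded generators. This would reduce null cone membership to polynomial identity testing (PIT). The hope was that null cone problems form a structured special case whose solution would shed light on general PIT. Garg, Ikenmeyer, Makam, Oliveira, Walter and Wigderson [GIMOWW] refuted the conjecture under standard assumptions. They asked whether null cone membership is nevertheless solvable in polynomial time, whether the null cone is defined by succinctly encoded invariants, and which problems in invariant theory are complete.

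### Previous results

**Algorithms.** Null cone membership is in P for tori, by linear programming, and for the left-right action [GGOW, IQS]. In both cases the capacity can be computed in time polynomial in the input size and $\log(1/\varepsilon)$ [SV, AGLOW]. For 3-tensors, the scaling algorithms whose iteration counts are polynomial in $N$ depend polynomially on $1/\varepsilon$ [BGOWW, BFGOWW, DSW]. This does not suffice to decide membership.

**Barriers to particular methods.** Invariants defining the null cone can need exponential degree [DM]. Approximate minimizers can lie exponentially far from the identity [FR].

**Hardness.** Lysikov and Walter [LW] proved that the more general orbit closure intersection problem is graph-isomorphism-hard for certain tensor actions, and gave completeness results for it. For null cone membership itself I know of no previous hardness beyond that of linear programming.

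**Relation to PIT.** Makam and Wigderson [MaWi] asked whether null cone algorithms could solve symbolic determinant identity testing. They gave negative evidence. Let $\mathrm{SING}_{n,m}$ be the variety of $m$-tuples of $n\times n$ matrices spanning only singular matrices. For $n,m\ge3$, it is not the null cone of any reductive group acting linearly on the space of tuples.

### New results

Circuits are division-free. Each gate is a variable, a rational constant, or the sum, difference or product of two earlier gates. There is no restriction on the degree.

**Theorem 1 (Universality).** *From a circuit with $s$ gates and outputs $f_1,\dots,f_r$, one can construct in polynomial time a symmetric tensor $T(x)\in\mathcal T_N$ with $N=s^{O(1)}$. Each entry is $0$, $\pm1$, a constant of the circuit, or a variable. For all complex $x$,*
$$T(x)\text{ is null}\iff f_1(x)=\dots=f_r(x)=0 .$$
*If there is a single output $f$, one can also construct a non-null symmetric tensor $T_*$ with entries in $\{0,1\}$ and a rational $\alpha>0$, such that every homogeneous invariant $P$ of degree $d>0$ satisfies*
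$$P(T(x))=P(T_*)\,f(x)^{\alpha d}. \tag{1}$$
*When $\alpha d\notin\mathbb Z$, this means $P(T(x))=P(T_*)=0$. Moreover,*
$$\operatorname{cap}(T(x))=\operatorname{cap}(T_*)\,|f(x)|^{\alpha}. \tag{2}$$
*These statements hold both for $\Gamma_N$ on tensors and for $\mathrm{SL}_N$ on cubic forms.*

For matrices, the invariants of $\mathrm{SL}_N^2$ are generated by the determinant, which is universal for formulas [Val]. Theorem 1 says that with one more tensor factor, the invariants become universal for general circuits.

PIT asks whether a circuit with constants $0,\pm1$ computes the zero polynomial. PosSLP asks whether such a circuit without variables computes a positive integer.

**Theorem 2 (Hardness).**

(a) *PIT reduces, by a deterministic polynomial-time many-one reduction, to null cone membership for 3-tensors with entries in $\{0,\pm1\}$. The same holds for cubic forms.*

(b) *PosSLP reduces in deterministic polynomial time, with four queries, to the following problem: given an integer 3-tensor $T$ and a rational $\varepsilon>0$ in binary, approximate $\operatorname{cap}(T)$ within $\varepsilon$.*

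So a deterministic polynomial-time algorithm for the 3-tensor null cone would derandomize all of PIT. Even short certificates of nullity would put PIT in NP; see [KI] for the consequences. Part (a) also gives hardness of orbit closure intersection and of moment polytope membership for 3-tensors, since an algorithm for either decides nullity.

Part (b) is an obstacle for randomized algorithms too. A $\operatorname{poly}(\log(1/\varepsilon))$ algorithm like those for tori and the left-right action would solve PosSLP. It would therefore simulate polynomial-time unit-cost real arithmetic and solve the sum-of-square-roots problem [ABKM]. To my knowledge, PosSLP is not known to lie in the polynomial hierarchy, and [BJ] gives conditional evidence that it is NP-hard. Exact semidefinite feasibility is known to be PosSLP-hard [TV]. Part (b) concerns only polynomially many digits of the optimal value.

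**Theorem 3 (Completeness).** *Null cone membership for each of the following actions reduces, by a polynomial-time many-one reduction, to null cone membership for 3-tensors, and also for cubic forms:*

1. *a product of general linear groups on a direct sum of tensor products of the standard representations and their duals;*
2. *$\mathrm{SL}_{n_1}\times\dots\times \mathrm{SL}_{n_k}$ on $\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_k}$, for arbitrary $k$;*
3. *$\mathrm{SL}_n$ on any irreducible representation, in its rational Gelfand–Tsetlin basis.*

*The action is part of the input, and the vector is given by its full list of rational coordinates.*

The search problem NNL in [GIMOWW] asks for homogeneous invariants over which the invariant ring is integral. Equivalently, their common zero set must be the null cone. Exponential degree bounds do not rule out small circuits for such invariants, because small circuits can have exponential degree.

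**Theorem 4 (No succinct Noether normalization).** *Let $C(T,y)$ be a circuit with any number of outputs, auxiliary variables $y$, and arbitrary complex constants. Suppose that each output is homogeneous in $T\in\mathcal T_N$, and that the polynomials obtained by specializing $y$ are invariants whose common zero set is the null cone. Then $C$ has $2^{N^{\Omega(1)}}$ gates.*

This bound is unconditional. It also applies to homogeneous separating invariants, since those of positive degree define the null cone.

I do not determine whether the 3-tensor null cone problem is in P or BPP. The question in [GIMOWW] about succinct *inhomogeneous* null cone definers also remains open.

**Method.** Section 3 realizes a circuit as the generator of an invariant ring. Sections 4 and 5 embed general representations into cubic forms. Simulating circuits by bilinear maps is familiar from weighted tree automata [MaWo]. Section 4 uses a block version of the idea that sufficiently sparse ("free") supports have diagonal moment maps, which is used in [DM, FR]. Semistability with respect to a character is taken from King [Kin].

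## 2. Preliminaries

All vector spaces have fixed bases, declared orthonormal. We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_{\rm op}$ for the operator norm. The first *marginal* of a 3-tensor is the Hermitian matrix
$$\rho_1(T)_{uv}=\sum_{y,z}T_{uyz}\overline{T_{vyz}}.$$
The other two are defined likewise. For a symmetric tensor all three coincide.

We use the following classical facts about the reductive group actions in this paper.

**(F1)** [MFK] Every orbit closure contains a unique closed orbit. Two orbit closures meet if and only if all invariants agree on them. In particular, a vector is null if and only if all homogeneous invariants of positive degree vanish on it.

**(F2)** [KN] A vector of minimal norm in its orbit has a closed orbit. A tensor has minimal norm in its $\Gamma_N$-orbit if and only if its three marginals are scalar matrices.

It follows that the capacity is the minimum norm on the unique closed orbit in the orbit closure. Hence *vectors on which all invariants agree have equal capacity*.

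We also need a capacity gap of the kind proved in [BGOWW].

**Lemma 5.** *A non-null integer tensor $T\in\mathcal T_N$ has $\operatorname{cap}(T)\ge N^{-3/2}$.*

*Proof.* By the first fundamental theorem for $\mathrm{SL}_N$, the invariants of degree $d$ are spanned by contractions of $T^{\otimes d}$ with products of Levi-Civita symbols. Such a product has entries in $\{0,\pm1\}$. So the corresponding invariant $P$ has integer coefficients and satisfies $|P(S)|\le\|S\|_1^d\le(N^{3/2}\|S\|)^d$ for all $S$. Some such $P$ with $d>0$ is nonzero at $T$. Then $1\le|P(T)|=|P(gT)|\le(N^{3/2}\|gT\|)^d$ for every $g\in\Gamma_N$. ∎

## 3. Circuits as invariant rings

Fix a circuit with gates $1,\dots,s$ in topological order and output gates $o_1,\dots,o_r$. Give gate $k$ its own space $V_k=\mathbb C^2$, with basis $e_0,e_1$. Let $H=\prod_k\mathrm{GL}(V_k)$. Let $W$ be the representation of $H$ whose points $w$ consist of:

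- a vector $t_k\in V_k$ for each input gate $k$ (a variable or a constant);
- a bilinear map $t_k\in V_k\otimes V_i^*\otimes V_j^*$ for each gate $k$ with arguments $i,j$, where $i=j$ is allowed;
- a covector $\ell_a\in V_{o_a}^*$ for each output.

Define $y_k=t_k$ at input gates and $y_k=t_k(y_i,y_j)$ at the other gates. Put
$$\Phi_a(w)=\ell_a(y_{o_a}).$$
Each $y_k$ depends equivariantly on $w$, so each $\Phi_a$ is invariant.

Set $p_k=1$ at input gates and $p_k=p_i+p_j$ otherwise. By induction, $y_k$ is homogeneous of degree $2p_k-1$ in $w$. Thus $\Phi_a$ is homogeneous of degree $2p_{o_a}\le2^s$.

For $u\in\mathbb C^r$, let $w_0(u)$ be the point whose input vectors are $e_0$, whose bilinear maps are $e_0\otimes e_0^*\otimes e_0^*$, and whose covectors are $\ell_a=u_ae_0^*$. Then $\Phi_a(w_0(u))=u_a$.

**Proposition 6.** $\mathbb C[W]^H=\mathbb C[\Phi_1,\dots,\Phi_r]$.

*Proof.* The condition that all $y_k$ are nonzero defines a nonempty Zariski-open subset of $W$. Let $w$ lie in it. After applying an element of $H$, we may assume that $y_k=e_0$ for all $k$. Then every input vector is $e_0$, every bilinear map satisfies $t_k(e_0,e_0)=e_0$, and $\ell_a(e_0)=\Phi_a(w)$.

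Put $b_k=s+1-k$ and act on $V_k$ by $\operatorname{diag}(1,\tau^{-b_k})$. The input vectors are fixed. The coefficient of $e_\gamma\otimes e_\beta^*\otimes e_{\beta'}^*$ in a bilinear map $t_k$ is multiplied by
$$\tau^{\beta b_i+\beta' b_j-\gamma b_k}.$$
Since $b_i,b_j>b_k$, the exponent is positive whenever $(\beta,\beta')\ne(0,0)$. For $(\beta,\beta')=(0,0)$, the coefficient with $\gamma=1$ is zero, and the coefficient with $\gamma=0$ stays equal to $1$. Finally, $\ell_a(e_0)$ is fixed and $\ell_a(e_1)$ is multiplied by a positive power of $\tau$.

Letting $\tau\to0$ shows that $w_0(\Phi_1(w),\dots,\Phi_r(w))$ lies in the orbit closure of $w$. Every invariant $Q$ therefore satisfies
$$Q(w)=Q\big(w_0(\Phi_1(w),\dots,\Phi_r(w))\big)$$
on a dense set, and hence everywhere. ∎

The circuit itself defines a point $w(x)\in W$. At an input gate labelled by a variable or constant $\xi$, take $t_k=(1,\xi)$. At the other gates take
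$$t_\times(v,v')=(v_0v_0',\ v_1v_1'),\qquad t_\pm(v,v')=(v_0v_0',\ v_1v_0'\pm v_0v_1').$$
Take $\ell_a=e_1^*$. By induction $y_k=(1,\text{value of gate }k)$, so
$$\Phi_a(w(x))=f_a(x). \tag{3}$$

It remains to transfer this representation, which depends on the circuit, to the standard action on 3-tensors.

## 4. Merging many tensors into one

Consider a finite list of vector spaces $B$, called *blocks*, each with an integer multiplicity $k_B\ge1$. Consider also a finite list of spaces
$$R_e=B_{e,1}\otimes B_{e,2}\otimes B_{e,3},$$
whose factors are blocks, not necessarily distinct. The group $L=\prod_B\mathrm{GL}(B)$ acts on $R=\bigoplus_eR_e$. Define the character
$$\delta(h)=\prod_B\det(h_B)^{k_B}.$$

**Lemma 7.** *In time polynomial in the lengths of the lists, the dimensions and the multiplicities, one can construct an integer $q\ge1$ and an $L$-equivariant linear map $\Lambda$ from $R$ to the symmetric 3-tensors on*
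$$\mathbb C^N=\bigoplus_BB^{\oplus qk_B}$$
*with the following properties.*

1. *Each entry of $\Lambda(t)$ is zero or an entry of $t$.*
2. *If $|\delta|$ is bounded on $\{h\in L:\|ht_e\|\le1\text{ for all }e\}$, then $\Lambda(t)$ is not null for $\Gamma_N$.*

Here $h\in L$ acts by $h_B$ on every copy of $B$, so its determinant on $\mathbb C^N$ is $\delta(h)^q$.

*Proof.* **Construction.** List all tuples $\nu=(e,j_1,j_2,j_3)$ with $1\le j_i\le k_{B_{e,i}}$. If there are $\mu$ of them, assign them distinct integers $a_\nu\in(2\mu,3\mu]$, and put $q=18\mu+1$. The numbers $a_\nu$, $2a_\nu$, $3a_\nu$ lie in the disjoint intervals $(2\mu,3\mu]$, $(4\mu,6\mu]$, $(6\mu,9\mu]$. Hence the $6\mu$ residues
$$\pm a_\nu,\quad\pm2a_\nu,\quad\pm3a_\nu \pmod q$$
are distinct and nonzero.

Label the copies of $B$ as $B[j,\tau]$, with $1\le j\le k_B$ and $\tau\in\mathbb Z/q$. For each $\nu$ and $\tau$, call
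$$\big(B_{e,1}[j_1,\tau],\ \ B_{e,2}[j_2,\tau+a_\nu],\ \ B_{e,3}[j_3,\tau+3a_\nu]\big)$$
a *placement*. Its three copies are distinct. Moreover, *two distinct copies lie together in at most one placement*. Indeed, the difference of their second labels determines $\nu$ and their positions in the triple, and then $\tau$ is determined.

Put $t_e$ on every placement belonging to $e$. Let $\Lambda(t)$ be the sum of all these tensors, each taken under all six permutations of the tensor factors. The summands have disjoint supports. This gives property 1 and the inequality $\|\Lambda(t)\|\ge\|t_e\|$ for every $e$. Equivariance is clear.

**The marginal.** Let $\rho$ be the marginal of $\Lambda(t)$, for any $t\in R$. Suppose that $\Lambda(t)_{uyz}$ and $\Lambda(t)_{vyz}$ are both nonzero. The copies containing $y$ and $z$ determine the placement, so $u$ and $v$ lie in the same copy. Thus $\rho$ is block diagonal. Counting the placements through $B[j,\tau]$, its block on that copy is
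$$2\sum_{(e,i):\,B_{e,i}=B}\Big(\prod_{i'\ne i}k_{B_{e,i'}}\Big)\rho_i(t_e).$$
This does not depend on $j$ or $\tau$.

**Property 2.** Let $L^1=\ker\delta$. We first show that $0\notin\overline{L^1t}$. Otherwise, for every $\varepsilon>0$ some $h\in L^1$ has $\|ht_e\|\le\varepsilon^3$ for all $e$. Multiplying every $h_B$ by $\varepsilon^{-1}$ gives an element of the set in property 2 with $\delta=\varepsilon^{-N/q}$. This contradicts boundedness.

Choose $t'\in\overline{L^1t}$ minimizing $\|\Lambda(t')\|$, and put $S=\Lambda(t')\ne0$. Let $\rho$ be the marginal of $S$, and put $J=\rho-(\operatorname{tr}\rho/N)I$. The matrix $J$ is Hermitian, traceless and block diagonal, with equal blocks on all copies of each $B$. So for real $\theta$, the matrix $e^{\theta J}$ comes from an element of $L^1$. By minimality,
$$0=\frac{d}{d\theta}\Big|_{\theta=0}\big\|(e^{\theta J})^{\otimes3}S\big\|^2=6\operatorname{tr}(J\rho)=6\operatorname{tr}(J^2).$$
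Thus $J=0$, and all marginals of $S$ are scalar. By (F2), $S$ is not null. Since $S\in\overline{\Gamma_N\Lambda(t)}$, (F1) shows that $\Lambda(t)$ is not null either. ∎

## 5. The embedding theorem

Let $G=\prod_i\mathrm{GL}(V_i)$, where the dimensions are now arbitrary. A *presentation* of a $G$-module $W$ is a list of $G$-modules of the following form.

- It begins with all the $V_i$ and $V_i^*$.
- Each later member $E_j$ comes with an injective equivariant map $\sigma_j:E_j\to X_j\otimes Y_j$, given by a rational matrix, where $X_j$ and $Y_j$ are earlier members.
- $W=\bigoplus_aW_a$ is a direct sum of members, with repetitions allowed.

Define $\operatorname{ord}V_i=\operatorname{ord}V_i^*=1$ and $\operatorname{ord}E_j=\operatorname{ord}X_j+\operatorname{ord}Y_j$. Let $D$ be the largest order.

Fix a character $\chi(g)=\prod_i\det(g_i)^{c_i}$. A *semi-invariant of level $m$* is a polynomial $Q$ on $W$ with $Q(gw)=\chi(g)^mQ(w)$. A point is *$\chi$-semistable* if some semi-invariant of positive level is nonzero at it.

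**Theorem 8.** *Let $M\ge1$ be an integer such that every semi-invariant of level $m\ge1$ has degree at most $Mm$. In time polynomial in the size of the presentation, $D$, $M$ and $\sum_i|c_i|$, one can construct integers $1\le q\le N$ and an affine-linear map $F$ from $W$ to the symmetric tensors in $\mathcal T_N$, with the following properties.*

(a) *Each entry of $F(w)$ is $0$, $1$, an entry of some $\sigma_j$, or a coordinate of $w$.*

(b) *There is a homomorphism $\iota:G\to\mathrm{GL}_N$ with $F(gw)=\iota(g)F(w)$ and $\det\iota(g)=\chi(g)^q$.*

(c) *If $P\neq 0$ is a homogeneous $\mathrm{SL}_N$-invariant of cubic forms of degree $d$, then $P\circ F$ is a semi-invariant of level $3qd/N$.*

(d) *The following are equivalent: $w$ is $\chi$-semistable; $F(w)$ is not null for $\Gamma_N$; $F(w)$ is not null for $\mathrm{SL}_N$.*

*Proof.* **Construction.** Let $\mathcal P$ consist of all the $V_i$ and $E_j$, and put
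$$n=\sum_{B\in\mathcal P}\dim B,\qquad K=2MD+\sum_i|c_i|.$$
We apply Lemma 7. The blocks are $B$ and $B^*$ for each $B\in\mathcal P$, together with a line $Z=\mathbb Cz$. Note that $L$ acts on $B$ and $B^*$ *independently*. The multiplicities are
$$k_{V_i}=K+c_i,\qquad k_Z=K(n+1),\qquad k_B=K\ \text{ for all other blocks}.$$
The tuple $t(w)$ consists of the following tensors:

- $z\otimes z\otimes z$;
- $I_B\otimes z\in B\otimes B^*\otimes Z$ for each $B\in\mathcal P$, where $I_B$ is the identity;
- $\sigma_j\in X_j\otimes Y_j\otimes E_j^*$ for each $j$;
- $w_a\otimes z\otimes z\in W_a\otimes Z\otimes Z$ for each component $w_a$ of $w$.

Set $F(w)=\Lambda(t(w))$. Property (a) is immediate.

**Proof of (b) and (c).** Map $G$ to $L$ by its natural action on each block, with the trivial action on $Z$. This fixes the first three kinds of tensors, so $gt(w)=t(gw)$. The determinants on $B$ and $B^*$ are reciprocal, so $\delta$ pulls back to $\chi$. This proves (b).

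For $P$ as in (c), invariance under the centre of $\mathrm{SL}_N$ forces $N\mid3d$. Then $P(hT)=\det(h)^{3d/N}P(T)$ for all $h\in\mathrm{GL}_N$. So (b) implies (c).

**Proof of (d).** If $F(w)$ is not null for $\Gamma_N$, it is not null for the diagonal subgroup $\mathrm{SL}_N$. If it is not null for $\mathrm{SL}_N$, then $w$ is $\chi$-semistable by (F1) and (c).

For the remaining implication, fix a semi-invariant $Q$ of level $m\ge1$ with $Q(w)\ne0$. Let $h\in L$ send every tensor in $t(w)$ to a tensor of norm at most $1$. By Lemma 7, it suffices to bound $|\delta(h)|$. Below, $C$ denotes constants that may depend on everything except $h$.

We compare $h$ with the element $g=(h_{V_i})_i$ of $G$. For $B\in\mathcal P$, let $A_B=h_Bh_{B^*}^{\mathsf T}$, which is the matrix of $hI_B$. Define
$$\zeta=-\log|h_Z|,\qquad \eta=\max\Big(0,\ \max_{B\in\mathcal P}\log\|A_B^{-1}\|_{\rm op}\Big).$$
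The four kinds of tensors give, respectively,
$$\zeta\ge0,\qquad\|A_B\|\le e^\zeta,\qquad\|h\sigma_j\|\le1,\qquad\|h_{W_a}w_a\|\le e^{2\zeta}. \tag{4}$$

*Step 1: bounding $\delta(h)$ by $\chi(g)$.* The matrices $A_B$ have $n$ singular values in total, all at most $e^\zeta$. If $\eta>0$, one of them equals $e^{-\eta}$. Hence $\sum_B\log|\det A_B|\le n\zeta-\eta$. It follows that
$$\begin{aligned}\log|\delta(h)|&=\log|\chi(g)|+K\sum_{B\in\mathcal P}\log|\det A_B|-K(n+1)\zeta\\&\le\log|\chi(g)|-K(\eta+\zeta).\end{aligned}\tag{5}$$

*Step 2: comparing the actions of $h$ and $g$.* For a member $X$ of the presentation, let $\pi_X(g)$ be the action of $g$ on $X$, and put $\Theta_X=\pi_X(g)h_X^{-1}$. We claim that
$$\|\Theta_X\|_{\rm op}\le C\,e^{(2\operatorname{ord}X-1)\eta}. \tag{6}$$
For the initial members this holds because $\Theta_{V_i}=I$ and $\Theta_{V_i^*}=(A_{V_i}^{\mathsf T})^{-1}$.

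Now consider a later member with map $\sigma:E\to X\otimes Y$. As a matrix,
$$h\sigma=(h_X\otimes h_Y)\,\sigma\,h_{E^*}^{\mathsf T}=(h_X\otimes h_Y)\,\sigma\,h_E^{-1}A_E.$$
Equivariance of $\sigma$ gives
$$\sigma\,\Theta_E=(\pi_X(g)\otimes\pi_Y(g))\,\sigma\,h_E^{-1}=(\Theta_X\otimes\Theta_Y)\,(h\sigma)\,A_E^{-1}.$$
Multiply by a fixed left inverse of $\sigma$ and use (4). This yields $\|\Theta_E\|_{\rm op}\le C\|\Theta_X\|_{\rm op}\|\Theta_Y\|_{\rm op}e^\eta$, and (6) follows by induction.

*Step 3: bounding $\chi(g)$.* Since $gw_a=\Theta_{W_a}h_{W_a}w_a$, inequalities (4) and (6) give $\|gw\|\le Ce^{2D(\eta+\zeta)}$. Since $\deg Q\le Mm$,
$$|\chi(g)|^m|Q(w)|=|Q(gw)|\le C(1+\|gw\|)^{Mm}.$$
Therefore $\log|\chi(g)|\le C+2MD(\eta+\zeta)$. As $K\ge2MD$, inequality (5) gives $\log|\delta(h)|\le C$. ∎

## 6. Proofs of the main theorems

We will use the following observation. Let $H$ be a product of general linear groups acting on a presented module $W$. Add a line $U$, and let $G=H\times\mathrm{GL}(U)$ act on $U\otimes W\cong W$, with $\chi=\det_U$. Extend the presentation by the modules $U\otimes W_a$. The semi-invariants of level $m$ are exactly the homogeneous $H$-invariants of degree $m$. So Theorem 8 applies with $M=1$, and a point is $\chi$-semistable if and only if it is not null for $H$. We call this *adding a scalar*.

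### Proof of Theorem 1

Take $H$ and $W$ from Section 3. Present each summand of $W$ by appending one tensor factor at a time, with identity matrices as the $\sigma_j$. Add a scalar. The presentation has $O(s)$ members of bounded dimension and order. Theorem 8 therefore gives a map $F$ with $N=s^{O(1)}$. Define
$$T(x)=F(w(x)).$$
Its entries have the required form by Theorem 8(a). By Theorem 8(d), Proposition 6 and (3), it is null if and only if all $f_a(x)$ vanish.

Now let $r=1$. Write $\Phi=\Phi_1$ and $\Delta=\deg\Phi=2p_{o_1}$. Put
$$T_*=F(w_0(1)),\qquad\alpha=\frac{3q}{N\Delta}.$$
The tensor $T_*$ has entries in $\{0,1\}$. It is not null, because $\Phi(w_0(1))=1$.

Let $P$ be a homogeneous invariant of degree $d>0$ for either action. Its restriction to symmetric tensors is $\mathrm{SL}_N$-invariant. By Theorem 8(c), $P\circ F$ is zero or a homogeneous $H$-invariant of degree $\alpha d\Delta$. By Proposition 6, it is zero if $\alpha d\notin\mathbb Z$, and otherwise equals $c\,\Phi^{\alpha d}$ for some constant $c$. Evaluating at $w_0(1)$ gives $c=P(T_*)$. Evaluating at $w(x)$ gives (1).

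If $f(x)=0$, both sides of (2) vanish. Otherwise let $\lambda=\exp(\alpha\log f(x))$, for any branch of the logarithm. By (1), all invariants agree on $T(x)$ and $\lambda T_*$. These tensors therefore have equal capacity, which is (2). ∎

**Corollary 9.** *$\mathrm{SING}_{n,m}$ is the preimage of the null cone of $\mathcal T_N$ under an injective affine-linear map, with $N=(nm)^{O(1)}$.*

*Proof.* We claim that $mn^2+1$ polynomials $f_y(X)=\det(\sum_iy_iX_i)$ with $y\in\mathbb Z^m$ suffice to define $\mathrm{SING}_{n,m}$. Choose them successively. In each irreducible component of the current zero set that is not contained in $\mathrm{SING}_{n,m}$, pick a point outside $\mathrm{SING}_{n,m}$. Then choose $y$ with $f_y$ nonzero at all these points. Each step lowers the maximum dimension of such components, which proves the claim.

Determinants have division-free circuits of polynomial size, so Theorem 1 applies. The map is injective because every variable occurs as an entry. ∎

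So although $\mathrm{SING}_{n,m}$ is not a null cone [MaWi], it is an affine section of a null cone of polynomial size.

### Proof of Theorem 2

(a) We first remove the variables by the standard substitution; compare [ABKM]. A circuit with $s$ gates and constants $0,\pm1$ computes an integer polynomial $f$ of degree less than $2^s$. By induction on the gates, the absolute values of its coefficients sum to at most $2^{2^s}$.

The substitution $x_i=y^{2^{si}}$ sends distinct monomials of $f$ to distinct monomials. If $f\ne0$, Cauchy's bound shows that the resulting univariate polynomial has no root of modulus greater than $1+2^{2^s}$. So substitute $y=2^{2^{s+1}}$. Repeated squaring gives a variable-free circuit with $O(s^2)$ gates and constants $0,\pm1$, whose value is zero if and only if $f\equiv0$. Apply Theorem 1 to this circuit.

(b) Suppose a variable-free circuit with constants $0,\pm1$ computes an integer $a\ne0$. Theorem 1 gives non-null integer tensors $T,T_*$ and a rational $\alpha\le3/2$ with
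$$\log_2|a|=\frac{\log_2\operatorname{cap}(T)-\log_2\operatorname{cap}(T_*)}{\alpha}.$$
Query both capacities with $\varepsilon=\alpha/(1000N^2)$, which has polynomial bit length. By Lemma 5, each answer has relative error at most $\alpha/1000$. Thus two queries let us compute $\log_2|a|$ within $0.01$.

Given an instance of PosSLP, replace its value $a$ by $2a-1$. This preserves the answer and ensures $a\ne0$. Compute an estimate $u$ of $\log_2|a|$ as above, and put $k=\lceil u+1.01\rceil$. Then
$$\tfrac18\le|a|/2^k\le\tfrac12.$$
The positive integer $k$ has polynomial bit length, so we can construct a circuit of polynomial size for the positive integer $2^k+a$. The quantity $\log_2(2^k+a)-k$ is at least $\log_2(9/8)>0.16$ if $a>0$, and at most $\log_2(7/8)<-0.19$ if $a<0$. Two more queries distinguish these cases. ∎

**Remarks.** By Lemma 5, the tensors in (a) have capacity either $0$ or at least $N^{-3/2}$. Hence even approximating the capacity to inverse-polynomial additive error is PIT-hard.

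For the single-output representations of $\mathrm{GL}_2^s$ in Section 3, null cone membership is polynomial-time *equivalent* to PIT. Hardness follows from (3) and the substitution in (a). Conversely, by Proposition 6, $w$ is null if and only if $\Phi(w)=0$, and $\Phi$ has a circuit of size $O(s)$.

### Proof of Theorem 3

In each case we give a presentation and a character such that $\chi$-semistable means non-null, with all parameters of Theorem 8 polynomially bounded. The reduction is then $w\mapsto F(w)$.

*Case 1.* Present each summand one factor at a time, and add a scalar.

*Case 2.* Present the tensor product one factor at a time. Put $M=\prod_in_i$ and $c_i=M/n_i$. The semi-invariants of level $m$ are exactly the homogeneous $\prod_i\mathrm{SL}_{n_i}$-invariants of degree $Mm$. Every homogeneous invariant of positive degree has a power of such a degree.

*Case 3.* We may assume that $W$ is nontrivial, so $n\le\dim W$. Let $V=\mathbb C^n$, and write the highest weight of $W$ as a sum of fundamental weights. Each fundamental module is $\bigwedge^jV$ or $\bigwedge^jV^*$ with $j\le n/2$. Present those that occur using the inclusions $\bigwedge^iV\subset\bigwedge^{i-1}V\otimes V$, and likewise for $V^*$. Then add the fundamental weights one at a time, using the Cartan inclusions $V_{\lambda+\omega}\subset V_\lambda\otimes V_\omega$.

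By Weyl's dimension formula, adding a fundamental weight strictly increases the dimension. So there are at most $\dim W$ Cartan steps, every member has dimension at most $\dim W$, and $D\le n\dim W$. In Gelfand–Tsetlin bases the Lie algebra generators act by explicit rational matrices of polynomial bit size. Each inclusion is therefore found by solving a linear system of polynomial size.

The inclusions make all members $\mathrm{GL}_n$-modules, and a scalar matrix $\tau I$ acts on $W$ by $\tau^\gamma$ for some integer $\gamma$. If $\gamma=0$, the orbits of $\mathrm{SL}_n$ and $\mathrm{GL}_n$ on $W$ coincide, and we add a scalar. Otherwise take $\chi=\det^{\operatorname{sgn}\gamma}$. The nonzero homogeneous $\mathrm{SL}_n$-invariants of degree $d$ are then exactly the nonzero semi-invariants of level $d|\gamma|/n$. So $M=n$ works. ∎

### Proof of Theorem 4

We show that the degrees of the outputs must have exponentially many prime divisors in total.

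**Claim.** *There is a constant $c>0$ such that the following holds for all large $N$ and every prime $p$ with $3N<p\le2^{N^c}$. There is a non-null tensor $S_p\in\mathcal T_N$ such that every homogeneous invariant that is nonzero at $S_p$ has degree divisible by $p$.*

Take the square-and-multiply circuit for $x^p$. It has at most $2\log_2p+1$ gates, and its invariant $\Phi$ has degree $2p$. The proof of Theorem 1 gives a map $F:W\to\mathcal T_{N_0}$ with $q\le N_0=(\log p)^{O(1)}$. For a small enough absolute constant $c$ and all large $N$, we have $N_0\le N$. Define
$$\widetilde F(w)=F(w)+\sum_{i=N_0+1}^{N}e_i^{\otimes3},\qquad S_p=\widetilde F(w_0(1)).$$

We check that $S_p$ is not null. By (F2), the orbit closure of $F(w_0(1))$ contains a nonzero tensor $S$ with scalar marginals. These marginals are equal, since they have the same trace. The orbit closure of $S_p$ contains $S+\sum_{i>N_0}e_i^{\otimes3}$. Rescaling the new basis vectors makes all marginals of this tensor scalar. The null cone is closed and stable under $\mathrm{GL}_N^3$, so (F2) shows that $S_p$ is not null.

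Let $P$ be a homogeneous invariant of degree $d$ with $P(S_p)\ne0$. Extend $\iota(g)$ by the identity on the new coordinates. Then Theorem 8(b), and therefore also (c), holds for $\widetilde F$. Thus $P\circ\widetilde F$ is a nonzero homogeneous $H$-invariant of degree $3qd/N$. By Proposition 6, this degree is a multiple of $2p$. In particular $p\mid3qd$. Since $p>3N\ge3q$, we get $p\mid d$. This proves the claim.

Now let $C$ be as in the theorem, with $s$ gates, and put $X=2^{N^c}$. It has at most $s$ outputs, each of degree at most $2^s$ in $T$. Every nonzero output has positive degree in $T$, because it vanishes at $T=0$. For every prime $p\in(3N,X]$, some specialization of some output is nonzero at $S_p$, so $p$ divides the degree of that output. Taking the product of the degrees of the nonzero outputs, and using Chebyshev's estimates,
$$2^{s^2}\ \ge\prod_{\substack{3N<p\le X\\ p\text{ prime}}}p\ =\ 2^{\Omega(X)}.$$
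Hence $s=\Omega(\sqrt X)=2^{N^{\Omega(1)}}$. ∎
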